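\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite,hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Del}{Del}

\title{Stretch Factors and Distance Sums of Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stretch factor of a plane straight-line graph is the largest ratio between the graph distance and the Euclidean distance of two vertices. We compute it exactly in $\Ot(n^{3/2})$ expected time, where the previous bound was $n^{2-o(1)}$. We also compute the sum of all distances in a weighted directed planar graph in deterministic time $\Ot(n^{3/2})$, improving a bound of $\Ot(n^{5/3})$. Both results follow from a structure theorem: the vertex pairs of a planar graph can be partitioned into products $A\times B$, with $\sum(|A|+|B|)=O(n^{3/2}\log^4 n)$, so that within each product all pairs have shortest paths through a common vertex. The exponent in this theorem is optimal. The proof combines the additively weighted Voronoi diagrams on the two sides of a cut.
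\end{abstract}

\section{Introduction}

Questions about many distances at once become easy when the shortest paths all pass through one vertex, a \emph{hub}. If a vertex of a tree separates a set $A$ from a set $B$, for instance, then the $|A|\cdot|B|$ distances from $A$ to $B$ can be summed, counted or searched using only the $|A|+|B|$ distances to that vertex. Here we divide all vertex pairs of a planar graph among hubs in this way, at nearly the least possible cost. Our tool is the one with which Eppstein~\cite{Epp} extended the Erd\H{o}s--Anning theorem to non-Euclidean surfaces. One treats differences of distances as the additive weights of a Voronoi diagram. The cells of this diagram are star-shaped whatever the metric may be, and so planarity alone limits the ways in which they can meet.

Our first application is to the \emph{stretch factor}, or dilation, of a plane straight-line graph with Euclidean edge lengths: the maximum of $d(u,v)/|uv|$ over pairs of distinct vertices. Narasimhan and Smid studied its approximation in 2000~\cite{NS}. Fast exact algorithms are known for paths, trees and cycles~\cite{AKK} and for graphs of bounded treewidth~\cite{CK}. For arbitrary plane graphs, the best bound we know of is Wulff-Nilsen's $O(n^2(\log\log n)^4/\log n)$ expected time, from 2008~\cite{WN}, which left open whether any exponent below two is possible.

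Wulff-Nilsen obtained the same bound for the diameter of a weighted planar graph and for its \emph{Wiener index}, the sum of all its distances. For these two problems, Cabello~\cite{Cab} used additively weighted Voronoi diagrams to reach time $\Ot(n^{11/6})$, and Gawrychowski, Kaplan, Mozes, Sharir and Weimann~\cite{GKMSW} improved this to $\Ot(n^{5/3})$. (The notation $\Ot$ hides polylogarithmic factors in the size of the graph.) Very recently, Zheng and Prigan~\cite{ZP} computed the diameter and all eccentricities in time $\Ot(n^{3/2})$.

Two difficulties stand in the way of a similar bound for the other problems. First, although planar separators provide $O(\sqrt n)$ candidate hubs for each vertex~\cite{GPPR}, they do not tell us which pairs use which hub. Second, Zheng and Prigan search the cell of each hub by means of envelopes of pseudolines. An envelope can detect whether a set of vertices meets a cell, but it does not count the vertices in the cell or allow them to be searched by Euclidean position.

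We prove the following results.

\begin{quotation}
\noindent\textit{The ordered vertex pairs of a weighted directed planar graph can be partitioned into products $A\times B$, each having a hub, with $\sum(|A|+|B|)=O(n^{3/2}\log^4 n)$. The partition can be found deterministically in time $\Ot(n^{3/2})$. For some graphs the sum must be $\Omega(n^{3/2})$.} (\cref{thm:partition} and \cref{ex:lower})

\smallskip
\noindent\textit{The stretch factor of a plane straight-line graph can be computed exactly in expected time $\Ot(n^{3/2})$.} (\cref{thm:stretch})

\smallskip
\noindent\textit{In a weighted directed planar graph, deterministic time $\Ot(n^{3/2})$ suffices to find the Wiener index, the sum of distances from each vertex, the number of distances below a threshold, and the distance of any given rank. If lengths are positive and shortest paths are unique, it also suffices to find all betweenness centralities.} (\cref{thm:sums} and \cref{cor:betweenness})
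\end{quotation}

We also show that an $O(n^\beta)$ algorithm for the Wiener index would detect negative triangles in dense $N$-vertex graphs in time $O(N^{2\beta})$ (\cref{thm:triangle}).

For a fixed source, a Voronoi diagram on the far side of a cut supplies a few \emph{witnesses} that certify which targets do not use a given hub. This much appears in the work of Zheng and Prigan, who build on~\cite{GKMSW,LP} and on the Voronoi diagram construction of Mozes and Prigan~\cite{MP}. \cref{sec:disks} proves these known facts in the form that we need. The new step, in \cref{sec:two}, is to obtain a second witness from the Voronoi diagram of the target, on the near side of the cut. Any site between the two witnesses then provides a single number by which the targets can be sorted, and sorting takes the place of pseudoline range searching.

\section{Preliminaries: hubs and star-shaped cells}

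Our graphs are strongly connected and have non-negative real lengths. (Negative lengths without negative cycles can be removed in time $\Ot(n)$ by a reweighting that preserves shortest paths~\cite{FR}.) We allow parallel edges but not loops. Each edge consists of two opposite \emph{darts}, whose lengths may differ. If the input lacks one of them, we supply it with a length too large for any shortest path to use. Connectivity of subgraphs refers to the undirected edges. We write $d(u,v)$ for the distance from $u$ to $v$, and charge unit time for real arithmetic.

\begin{definition}
The \emph{size} of a product $A\times B$ is $|A|+|B|$. A \emph{hub} for it is a vertex $h$ with $d(u,v)=d(u,h)+d(h,v)$ for all $u\in A$ and $v\in B$. A \emph{hub partition} of a set of vertex pairs is a partition into products, each stored with a hub $h$ and the distances $d(u,h)$ and $d(h,v)$. Its size is the total size of its products.
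\end{definition}

Let some vertices be designated as \emph{sites}, and give each site $s$ a weight $w(s)$. Site $t$ \emph{beats} site $s$ at a vertex $v$ if
\[
w(t)+d(t,v)<w(s)+d(s,v).
\]
We always assume that two sites never tie, and will arrange this by including infinitesimals in the weights. The \emph{Voronoi cell} of $s$ is the set of vertices at which no site beats it. The weights are \emph{non-degenerate} if each site belongs to its own cell. As on surfaces~\cite{Epp}, cells are star-shaped:

\begin{lemma}
\label{lem:star}
If $t$ beats $s$ at a vertex $y$ of a shortest path from $s$ to $v$, then $t$ beats $s$ at $v$. Consequently, a cell contains every shortest path from its site to any of its vertices.
\end{lemma}

\begin{proof}
We have $w(t)+d(t,v)\le w(t)+d(t,y)+d(y,v)<w(s)+d(s,y)+d(y,v)=w(s)+d(s,v)$.
\end{proof}

A \emph{dyadic interval} is a set of integers of the form $\{a2^b+1,\dots,(a+1)2^b\}$. Within $\{1,\dots,n\}$, each interval splits into $O(\log n)$ dyadic intervals, and each number belongs to $O(\log n)$ of them.

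\section{Voronoi diagrams in a disk}
\label{sec:disks}

Define a \emph{disk} to be a connected plane graph $H$ whose inner faces are triangles, whose outer face is bounded by a simple cycle of $k\ge3$ vertices, and in which every shortest path between two vertices of this cycle uses only edges of the cycle. The vertices of the cycle are the sites, numbered $1,\dots,k$ counterclockwise. For a site $s$, the \emph{$s$-order} of the other sites is $s+1,s+2,\dots,s-1$, modulo~$k$. We write $|H|$ for the number of edges.

\subsection{Intersection patterns of cells}

Two paths in a disk must meet if their endpoints alternate around its boundary. We apply this fact to two different Voronoi diagrams. The first application is a form of the pseudoline lemma of Zheng and Prigan~\cite{ZP}, which extends an argument of Li and Parter~\cite{LP}.

\begin{lemma}
\label{lem:arc}
Let $v$ and $v'$ be distinct vertices of a disk, and let $\delta(x)=d(x,v)-d(x,v')$. For every site $s$, the sites $t$ with $\delta(t)<\delta(s)$ form an interval in the $s$-order.
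\end{lemma}

\begin{proof}
Exchange the lengths of opposite darts, and form the Voronoi diagram of $v$ and $v'$ with weights $0$ and $\delta(s)$, breaking ties in favor of $v'$. The cell of $v$ is $\{x\mid\delta(x)<\delta(s)\}$, and $s$ lies in the cell of $v'$. Both cells are connected, by \cref{lem:star}. If a site $m$ in the cell of $v'$ lay between sites $t$ and $t'$ in the cell of $v$, there would be disjoint paths from $s$ to $m$ and from $t$ to $t'$, with alternating endpoints.
\end{proof}

For the second application, give the sites non-degenerate weights. Each subset $S$ of the sites has its own Voronoi diagram. Let $\Del(S)$ be the graph on $S$ in which two sites are adjacent when an edge of $H$ joins their cells in this diagram. Draw it with straight edges, placing the sites in order on a circle. Removing sites can only enlarge the remaining cells, so these graphs are \emph{hereditary}: if $S'\subseteq S$, then each edge of $\Del(S)$ with both ends in $S'$ belongs to $\Del(S')$.

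\begin{lemma}
\label{lem:delaunay}
Let $|S|\ge2$. The boundary path between consecutive sites $s$ and $t$ of $S$ consists of a subpath in the cell of $s$ followed by a subpath in the cell of $t$. If $|S|\ge3$, then $\Del(S)$ is a triangulation of the convex polygon on $S$.
\end{lemma}

\begin{proof}
A shortest path to a boundary vertex from the site of its cell follows the boundary and stays in that cell. It therefore passes through no other site of $S$. This proves the first statement.

Crossing edges of $\Del(S)$ would give disjoint paths with alternating endpoints, so there are none. Map each vertex of $H$ to the polygon vertex representing its cell, and extend this map linearly over edges and inner faces. By the first statement, the boundary of $H$ goes once around the polygon, so the map is onto the polygon. Each inner face maps to a vertex, edge or triangle of $\Del(S)$. Hence the triangles of $\Del(S)$ cover the polygon.
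\end{proof}

\subsection{Exits from a cell}

Fix a shortest path tree $T_s$ from each site $s$. Walking around this tree lists every dart of $H$ once, in an order that we call the \emph{tour} of $s$. Precisely, the tour begins with the boundary dart from $s$ to $s+1$. A dart of a non-tree edge is followed by the next dart counterclockwise around its tail. A dart of a tree edge is followed by the next dart counterclockwise after its reversal, around its head. The \emph{position} of a dart is its rank in the tour. The position of a vertex is that of the first dart leaving it. Tours do not depend on the weights.

Let $S$ contain $s$ and at least one other site, and let $C$ be the cell of $s$ in the diagram of $S$. By \cref{lem:star}, $C$ spans a subtree of $T_s$ containing the root. An \emph{exit} is a dart with its tail in $C$ and its head outside $C$. Its \emph{color} is the site whose cell contains its head.

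We extend this coloring to all positions. If the dart at position $p$ has its tail outside $C$, assign to $p$ the unique exit on the tree path from $s$ to that tail. Otherwise, assign to $p$ the first exit at or after~$p$. Give $p$ the color of its assigned exit, or the color $\infty$ if there is none. The finite colors that occur are exactly the neighbors of $s$ in $\Del(S)$.

\begin{lemma}
\label{lem:monotone}
Along the tour of $s$, the colors of positions are non-decreasing in the $s$-order.
\end{lemma}

\begin{proof}
When an exit is a tree dart, the darts with tails in the subtree below it follow it immediately in the tour. So the assigned exit moves monotonically with $p$, and it is enough to compare two exits of different colors $t$ and $t'$.

Add a vertex $z$ in the outer face, adjacent to $s$, $t$ and $t'$, and contract the subtree on $C$ into~$s$. The exits now appear counterclockwise around $s$ in tour order, starting from edge $sz$. Continue the two exits through their cells to $t$ and $t'$, and from there to $z$. With edge $sz$, this gives three internally disjoint paths from $s$ to $z$. Their cyclic order at $s$ is the reverse of their order at $z$, which is fixed by the order of $s,t,t'$ on the boundary. It is therefore the same as it would be for straight chords from $s$ to $t$ and $t'$, for which the earlier site comes first.
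\end{proof}

We use Klein's theorem on multiple-source shortest paths~\cite{Klein}: one can choose the trees $T_1,\dots,T_k$ so that passing through them in order takes $O(|H|)$ edge insertions and deletions in total, and find these changes in time $O(|H|\log|H|)$. The non-tree edges form a spanning tree of the dual graph, which we root at the outer face. Each change is one link or cut in each of the two trees, and $O(1)$ splits and joins of the cyclic tour. Store the trees as dynamic trees~\cite{ST} and the tour as a balanced search tree, and make these structures persistent~\cite{DSST}.

After this \emph{preprocessing}, which takes time $\Ot(|H|)$, we can do the following for any site $s$ in time $\Ot(1)$: find $d(s,v)$ by adding lengths along $T_s$; convert between darts and positions; and find the depth of a node, or its ancestor at a given depth, in either tree. The next proof uses binary search in the dual tree, an idea of Mozes and Prigan~\cite{MP}.

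\begin{lemma}
\label{lem:color}
After preprocessing, if $|S|\le4$, the color of any position $p$ can be found in time $\Ot(1)$.
\end{lemma}

\begin{proof}
Four distance queries determine the cell of any vertex. If the tail of dart $p$ is outside $C$, binary search among its ancestors finds the assigned exit. Suppose that the tail is in $C$.

A non-tree edge whose darts have positions $p_1<p_2$ \emph{encloses} the positions $p_1+1,\dots,p_2$. These intervals are nested or disjoint. The edges enclosing $p$ form the path in the dual tree from the face immediately clockwise of dart $p$, at its tail, to the outer face. Call a non-tree edge \emph{interior} if both its ends are in $C$. The cycle that an interior edge forms with $T_s$ lies in $C$. So does every vertex inside this cycle, because any other cell is connected to its site on the boundary. The darts at positions $p_1,\dots,p_2$ lie on or inside the cycle, and hence have both ends in $C$.

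It follows that, of the edges enclosing $p$, the interior ones are innermost. If there are any, find the outermost of them by binary search and replace $p$ by the position of its first dart. This does not change the assigned exit. Now no interior edge encloses $p$.

As long as dart $p$ is not an exit, it is either a tree dart within $C$ or the first dart of an interior edge. Advance to $p+1$ in the first case, and to the position after the second dart of the edge in the second case. This step skips no exit, keeps the tail in $C$, and leaves the set of enclosing edges unchanged. In both cases it moves to the next dart along the same face. Positions increase, so on a triangular face we reach an exit within three steps.

On the outer face, the darts go from each site to the next. By \cref{lem:delaunay} exactly one of them is an exit, and binary search along the boundary finds it. If its position is at least $p$, it is the assigned exit. Otherwise the steps would run off the end of the tour, and the color is $\infty$.
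\end{proof}

\subsection{Witness lists}

\begin{definition}
A \emph{witness list} for a site $s$, with respect to weights on all $k$ sites, is a partition of the tour of $s$ into intervals, each labeled by a site other than $s$, with the following property. If $v$ is outside the cell of $s$, then the label of the interval containing the position of $v$ beats $s$ at $v$.
\end{definition}

\begin{lemma}
\label{lem:witness}
After preprocessing, given any non-degenerate weights, we can find witness lists for all sites, with $O(k)$ intervals in total, in time $\Ot(k)$.
\end{lemma}

\begin{proof}
By \cref{lem:monotone,lem:color}, binary search determines $\Del(S)$ for any four sites in time $\Ot(1)$. Call this a \emph{test}. We first construct $\Del(\{1,\dots,k\})$ with $O(k\log k)$ tests, imitating the usual divide-and-conquer algorithm for Delaunay triangulations~\cite{GS}.

Split an interval $S$ of sites into a lower half $S_1$ and an upper half $S_2$, and construct their graphs recursively. The edges of $\Del(S)$ between the halves belong to a strip of triangles, beginning at the edge from $\min S_1$ to $\max S_2$ and ending at the edge from $\max S_1$ to $\min S_2$. By heredity, the remaining edges of $\Del(S)$ are those edges of $\Del(S_1)$ and $\Del(S_2)$ that do not cross the strip. Given a strip edge $ab$, with $a\in S_1$ and $b\in S_2$, we must find the next triangle $abc$, where $a<c<b$.

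Let $c_1<\dots<c_r$ be the neighbors of $a$ in $\Del(S_1)$ that exceed $a$ and have not been discarded. If $c\in S_1$, it is one of these. While $r\ge2$ and $ac_r$ is absent from $\Del(\{a,c_{r-1},c_r,b\})$, discard $c_r$ from the list of $a$. By heredity it is not adjacent to $a$ in $\Del(S)$.

When this stops, $c\ne c_i$ for all $i<r$. For suppose that $c=c_i$, and let $S'=\{a,c_i,\dots,c_r,b\}$. By heredity, $\Del(S'\setminus\{b\})$ is the fan of triangles at $a$, so $\Del(S')$ has no edge between non-consecutive members of $c_i,\dots,c_r$. It does have the edge $c_ib$, so it must triangulate the polygon $c_i,\dots,c_r,b$ by edges at $b$. Then $c_{r-1}b$ belongs to $\Del(\{a,c_{r-1},c_r,b\})$, where it crosses $ac_r$, a contradiction.

Thus $S_1$ has at most one candidate $c'$ for $c$, and symmetrically $S_2$ has at most one candidate~$c''$. If both exist, a test of $\{a,c',c'',b\}$ decides between them, since $c=c'$ forces the diagonal $c'b$ and $c=c''$ forces $ac''$. Apart from three tests per triangle, every test discards an edge. The merge therefore takes $O(|S|)$ tests.

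Now let $t_1,\dots,t_r$ be the neighbors of a site $s$ in the full triangulation, in $s$-order. Set $p_1=1$, and let $p_{r+1}$ be one more than the length of the tour. For $2\le q\le r$, use binary search to find the first position $p_q$ whose color is at least $t_q$ in the diagram of $\{s,t_{q-1},t_q\}$. An exit of color $t_q$ in the full diagram remains an exit of that color in the diagram of any subset containing $s$ and $t_q$. By \cref{lem:monotone}, its position lies in $[p_q,p_{q+1})$. In particular these intervals are non-empty and partition the tour. Label $[p_q,p_{q+1})$ by $t_q$.

Let $v$ be outside the cell of $s$, and let the exit on its tree path have color $t_q$. Then $t_q$ beats $s$ at $v$, by \cref{lem:star}. The same exit is assigned to the position of $v$ in every diagram containing $s$ and $t_q$, so this position also lies in $[p_q,p_{q+1})$. Hence we have a witness list. The total number of intervals is the sum of the degrees in a triangulated $k$-gon, $4k-6$.
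\end{proof}

\section{Pairs of disks}
\label{sec:two}

\subsection{Sorting between two witnesses}

The following lemma is the central step of our proof. It shows that cell membership has a simple structure when it can be decided in two ways: by a witness that depends only on the weights, and by a witness that depends only on the vertex.

\begin{lemma}
\label{lem:sort}
Let $s$ be a site of a preprocessed disk $H$, let $(w_u)_{u\in A}$ be a family of weight functions, and let $B$ be a set of vertices. Call $(u,v)\in A\times B$ \emph{good} if $v$ is in the cell of $s$ for $w_u$. Suppose that we are given sites $t(u)\ne s$ and $t(v)\ne s$ for all $u\in A$ and $v\in B$ such that, whenever $(u,v)$ is not good, both $t(u)$ and $t(v)$ beat $s$ at $v$ for $w_u$. Then the good pairs can be partitioned into products of total size $O\bigl((|A|+|B|)\log^2|H|\bigr)$, in time $\Ot(|A|+|B|)$.
\end{lemma}

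\begin{proof}
Suppose first that a single site $m$ lies between $t(u)$ and $t(v)$ in the $s$-order, inclusively, for all $u$ and $v$. Sort $B$ by the key
\[
\kappa(v)=d(m,v)-d(s,v).
\]
We claim that the good partners of each $u$ form a suffix of this order. Let $(u,v')$ be good and $(u,v)$ not good. For both $t=t(u)$ and $t=t(v)$ we have
\[
w_u(t)+d(t,v)<w_u(s)+d(s,v)
\quad\text{and}\quad
w_u(t)+d(t,v')>w_u(s)+d(s,v').
\]
Subtracting gives $\delta(t)<\delta(s)$, in the notation of \cref{lem:arc}. By that lemma $\delta(m)<\delta(s)$, which is the inequality $\kappa(v)<\kappa(v')$. This proves the claim.

A pair is good exactly when $t(u)$ fails to beat $s$ at $v$, so each suffix can be found by binary search. Split the suffixes into dyadic intervals of ranks. For each dyadic interval, output the product of the set of $u$ that use it with the set of $v$ that it contains. Each element of $A$ or $B$ appears $O(\log|H|)$ times.

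In general, number the sites other than $s$ in $s$-order. The pairs with $t(u)=t(v)=m$ form a product of the kind just considered, for each $m$. Group the other pairs by the smallest dyadic interval containing both $t(u)$ and $t(v)$, and by which half of it contains $t(u)$. Each group is again such a product, with $m$ the last site of the lower half. Each element of $A$ or $B$ belongs to $O(\log k)$ groups.
\end{proof}

\subsection{A partition theorem for pairs of disks}

Consider disks $H'$ and $H$ with $k$ sites each, sets of vertices $U$ in $H'$ and $V$ in $H$, and an arbitrary real $k\times k$ matrix $D$. For $u\in U$ and $v\in V$, define
\[
F_{uv}(i,j)=d_{H'}(i,u)+D(i,j)+i\eps+j\eps^2+d_H(j,v),
\]
where $\eps$ is a positive infinitesimal. That is, these numbers are triples, compared lexicographically. The \emph{route} of $(u,v)$ is the unique pair $(i,j)$ minimizing $F_{uv}$. Each $u$ defines weights on the sites of $H$, and each $v$ defines weights on the sites of $H'$:
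\begin{align*}
w_u(j)&=\min_i\bigl(d_{H'}(i,u)+D(i,j)+i\eps+j\eps^2\bigr),\\
w'_v(i)&=\min_j\bigl(D(i,j)+i\eps+j\eps^2+d_H(j,v)\bigr).
\end{align*}
The infinitesimals prevent ties between sites. They also record the indices that attain these minima, which we denote by $\rho_u(j)$ and $\pi_v(i)$ respectively.

\begin{theorem}
\label{thm:two}
Let $n=|H|+|H'|$, and suppose that all weights $w_u$ and $w'_v$ are given and are non-degenerate. In time $\Ot\bigl(n+k(|U|+|V|)\bigr)$ we can partition $U\times V$ into products of total size $O\bigl(k(|U|+|V|)\log^4n\bigr)$, each labeled by a route common to all its pairs.
\end{theorem}

\begin{proof}
Apply \cref{lem:witness} to each $w_u$ in $H$ and each $w'_v$ in $H'$. For each $i$ and $j$, let
\[
U_{ij}=\{u\mid\rho_u(j)=i\}\quad\text{and}\quad V_{ij}=\{v\mid\pi_v(i)=j\},
\]
constructing only the non-empty sets. Every pair with route $(i,j)$ belongs to $U_{ij}\times V_{ij}$. For every pair $(u,v)$ in this product,
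\[
F_{uv}(i,j)=w_u(j)+d_H(j,v)=w'_v(i)+d_{H'}(i,u).
\]
Thus three conditions on such a pair are equivalent: its route is $(i,j)$; $v$ is in the cell of $j$ for $w_u$; and $u$ is in the cell of $i$ for $w'_v$.

Give each $u\in U_{ij}$ its witness list for site $j$ of $H$, and its own position in the tour of $i$ in $H'$. Give each $v\in V_{ij}$ its witness list for site $i$ of $H'$, and its own position in the tour of $j$ in $H$. Each witness list is used for only one pair $(i,j)$, so there are $O(k(|U|+|V|))$ intervals altogether. Split every interval into dyadic pieces, which inherit its label.

For dyadic intervals $I$ and $J$, let $A$ consist of the $u\in U_{ij}$ that have $I$ as a piece and have their position in $J$. Let $B$ consist of the $v\in V_{ij}$ that have $J$ as a piece and have their position in $I$. The products $A\times B$ partition $U_{ij}\times V_{ij}$: for a given pair $(u,v)$, $I$ must be the piece of $u$ containing the position of $v$, and $J$ the piece of $v$ containing the position of $u$. Each original interval contributes to $O(\log^2n)$ of these sets, which we assemble by sorting.

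Fix one such product. Let $t(u)$ be the label of $I$ in the list of $u$. Let $i_v$ be the label of $J$ in the list of $v$. This is a site of $H'$, and we transfer it to $H$ by setting $t(v)=\pi_v(i_v)$. Suppose that $(u,v)\in A\times B$ does not have route $(i,j)$. Then $t(u)$ beats $j$ at $v$ for $w_u$. Also $i_v$ beats $i$ at $u$ for $w'_v$, and therefore
\begin{align*}
w_u(t(v))+d_H(t(v),v)&\le F_{uv}(i_v,t(v))=w'_v(i_v)+d_{H'}(i_v,u)\\
&<w'_v(i)+d_{H'}(i,u)=w_u(j)+d_H(j,v).
\end{align*}
So $t(v)$ also beats $j$ at $v$ for $w_u$. If $t(v)=j$, this shows that every pair in $A\times\{v\}$ has route $(i,j)$, and we may replace $t(v)$ by any other site. Now \cref{lem:sort}, with $s=j$, partitions the pairs of $A\times B$ that have route $(i,j)$, at the cost of a further factor $O(\log^2n)$ in size.
\end{proof}

\section{Planar graphs}

\subsection{Examples}

We begin with a graph that limits how small a hub partition can be. It is a variant of a weighted grid of Abboud and Dahlgaard~\cite{AD}. Similar grids give lower bounds for distance labels~\cite{GPPR}.

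\begin{example}
\label{ex:grid}
Let $P$ be an $N\times N$ integer matrix whose entries have absolute value less than an integer $\eta$. Set $K=2\eta N^2$ and $M=2N^2K$. Take an $N\times N$ grid, with rows numbered downward and columns rightward. Extend row $i$ by an edge to a terminal $x_i$ on its left, and column $j$ by an edge to a terminal $y_j$ below it. Give vertical edges length $M$, and horizontal edges in row $i$ length $M+iK$. A shortest walk from $x_i$ to $y_j$ must use as few edges as possible, and then keep its horizontal edges as high as possible. So it follows row $i$ and then column $j$, and every other walk is longer by at least $K$.

At each grid point $(i,j)$, subdivide the edges to its left and below it, at distance $\eta$ from the point. Join the two new vertices by a shortcut of length $\eta+P_{ij}$. A shortest path that uses a shortcut uses neither of the two length-$\eta$ edges beside it. Replacing its shortcuts by these edges gives a walk in the original grid, and adds less than $K$ to its length. Hence the shortest path from $x_i$ to $y_j$ still follows row $i$ and column $j$, and uses only the shortcut at its corner:
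\[
d(x_i,y_j)=\Gamma_{ij}+P_{ij},\qquad\text{where }\Gamma_{ij}=(N+1-i+j)M+ijK-\eta.
\]
\end{example}

\begin{example}
\label{ex:lower}
Take $P=0$ in \cref{ex:grid} and attach $N$ leaves to each terminal, giving an undirected planar graph with $n=\Theta(N^2)$ vertices. Restrict any hub partition to the $N^4$ pairs that go from a leaf at some $x_i$ to a leaf at some $y_j$. Within a product $A\times B$ having a hub,
\[
d(u,v)-d(u,v')-d(u',v)+d(u',v')=0.
\]
For leaves at $x_i,x_{i'},y_j,y_{j'}$, the left side is $(i-i')(j-j')K$. So one of $A$ and $B$ lies at a single terminal, and $|A|\cdot|B|\le N(|A|+|B|)$. The partition therefore has size at least $N^3=\Omega(n^{3/2})$.
\end{example}

\subsection{Cuts with connected sides}

To apply \cref{thm:two} we must compute its weights. We use the following result of Fakcharoenphol and Rao~\cite{FR}. Consider a graph made of $O(k)$ individual darts and a constant number of complete directed graphs, each recording the distances among $k$ vertices listed in order around a face of some plane graph. After $\Ot(k^2)$ preprocessing, Dijkstra's algorithm can be run on this graph, from any initial labels, in time $\Ot(k)$.

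\begin{lemma}
\label{lem:cut}
Let a plane graph $G$ of size $O(n)$ be split into two connected vertex sets $L$ and $W$, joined by $k=O(\sqrt n)$ edges, and let $U\subseteq L$ and $V\subseteq W$. In time $\Ot\bigl(n+k(|U|+|V|)\bigr)$ we can find a hub partition of $U\times V$ of size $O\bigl(k(|U|+|V|)\log^4n\bigr)$, and the distances from each vertex of $U$ to all endpoints of the cut edges.
\end{lemma}

\begin{proof}
By duplicating a cut edge we may assume $k\ge3$. Since both sides are connected, the cut is dual to a simple cycle. Number its edges $x_jy_j$ in order along this cycle, with $x_j\in L$ and $y_j\in W$. Let $\Lambda$ exceed the total length of all darts of $G$.

Form $H$ from $G[W]$ by adding a surrounding cycle of $k$ sites, joining each site $j$ to $y_j$, and then placing in each inner face a new vertex joined to all its corners. Give the darts from $j$ to $y_j$ length zero, the darts of the surrounding cycle length $\Lambda$, and all other new darts length $k\Lambda$. A path that leaves the cycle must pay $k\Lambda$ to return to it, so $H$ is a disk. Distinct sites are at distance at least~$\Lambda$, and $d_H(j,v)=d_{G[W]}(y_j,v)$ for $v\in W$. Form $H'$ in the same way from $G[L]$, with the lengths of opposite darts exchanged, so that $d_{H'}(i,u)=d_{G[L]}(u,x_i)$.

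Let $D(i,j)=d_G(x_i,y_j)$. A shortest path from $u\in U$ to $v\in V$ may cross the cut many times. Splitting it just before its first crossing and just after its last shows that $d_G(u,v)$ is the real part of $\min F_{uv}$. If the route is $(i,j)$, then $y_j$ lies on a shortest path from $u$ to $v$, and $d_G(y_j,v)=d_H(j,v)$. In the same way, the real parts of $w_u(j)$ and $w'_v(i)$ are $d_G(u,y_j)$ and $d_G(x_i,v)$. These lie in $[0,\Lambda)$, so the weights are non-degenerate.

To compute them, form a graph on $2k$ nodes $x_i,y_j$ from the cut darts, the distances in $G[L]$ among the $x_i$, and the distances in $G[W]$ among the $y_j$. The preprocessed disks supply these distances in time $\Ot(k^2)=\Ot(n)$. Distances in this graph equal those in $G$. Run the algorithm of Fakcharoenphol and Rao with initial label $d_{H'}(i,u)+i\eps$ at each $x_i$. The final label of $y_j$ is $w_u(j)-j\eps^2$, and the real parts of the final labels are the distances from $u$. The weights $w'_v$ are found symmetrically in the reversed graph. Now apply \cref{thm:two}, taking $y_j$ as the hub of each product with route $(i,j)$.
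\end{proof}

Small balanced cuts with connected sides are a dual form of Miller's cycle separators~\cite{Mil}. We include a short derivation through spanning trees of low congestion, in the sense of~\cite{Ost}.

\begin{lemma}
\label{lem:separator}
A connected planar graph with $m\ge2$ vertices and maximum degree three can be split, in time $\Ot(m)$, into two connected sets of at least $m/4$ vertices each, joined by $O(\sqrt m)$ edges.
\end{lemma}

\begin{proof}
By the planar separator theorem~\cite{LT}, we can remove $O(\sqrt m)$ vertices in linear time, leaving components of at most $2m/3$ vertices. Construct a spanning tree of each component recursively, and extend their union to a spanning tree of the graph. Deleting any one edge of this tree defines a cut that splits at most one component. So the largest size $f(m)$ of such a cut satisfies $f(m)\le O(\sqrt m)+f(2m/3)$, and $f(m)=O(\sqrt m)$. A tree of maximum degree three has an edge with at least $m/4$ vertices on each side. Use the cut of this edge.
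\end{proof}

\subsection{Hub partitions of planar graphs}

\begin{theorem}
\label{thm:partition}
The ordered vertex pairs of an $n$-vertex weighted directed planar graph have a hub partition of size $O(n^{3/2}\log^4n)$, which can be constructed deterministically in time $\Ot(n^{3/2})$. Each of its products is a single pair or has disjoint factors.
\end{theorem}

\begin{proof}
We may assume that the graph $G$ is simple and has maximum degree three. To achieve this, replace each vertex by a path of zero-length edges with one vertex per incident edge. At the end, keep one representative of each path in the products, and replace each hub by its original vertex.

Starting with the whole vertex set, use \cref{lem:separator} to split each set $X$ of more than $\sqrt n$ vertices into connected sets $X_1$ and $X_2$. The final sets have at least $\sqrt n/4$ vertices, so there are $O(\sqrt n)$ splits. As in~\cite{ZP}, we can therefore afford time $\Ot(n)$ for each.

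Let $\partial X$ be the set of edges with exactly one end in $X$. Each was cut when some ancestor $Y$ of $X$ was split. Sizes decrease geometrically down the recursion, so $|\partial X|=O(\sqrt n)$. An edge cut at $Y$ belongs to $\partial X$ only for sets $X$ on two descending chains, whose sizes add to $O(|Y|)$. Consequently
\begin{equation}
\label{eq:sum}
\sum_X|X|\cdot|\partial X|=O\Bigl(\sum_Y|Y|^{3/2}\Bigr)=O\Bigl(\sum_{\ell\ge0}n\sqrt{(3/4)^\ell n}\Bigr)=O(n^{3/2}).
\end{equation}

For each split, let $W$ be the component of $G-X_1$ that contains $X_2$, and let $L$ be its complement in $G$. Then $L$ is connected, because every other component of $G-X_1$ attaches to $X_1$. The edges between $L$ and $W$ belong to $\partial X_1$, and include all edges between $X_1$ and $X_2$. Apply \cref{lem:cut} to $X_1\times X_2$ and, exchanging the sides, to $X_2\times X_1$. Since $|X|\le4|X_1|$, equation~\eqref{eq:sum} bounds the total size by $O(n^{3/2}\log^4n)$ and the total time by $\Ot(n^{3/2})$.

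There remain at most $n^{3/2}$ pairs that lie within a final set $X$. For each $u\in X$, the applications of \cref{lem:cut} have already found the distances from $u$ to the endpoints of $\partial X$. Dijkstra's algorithm in $G[X]$, started from these labels and the label zero at $u$, finds $d_G(u,v)$ for all $v\in X$ in time $\Ot(|X|)$. Make each remaining pair $(u,v)$ a product by itself, with hub $u$.
\end{proof}

\subsection{Stretch factors and distance sums}

For a single hub, the stretch factor can be found by the method that Agarwal et al.~\cite{AKK} used for paths and trees. As in that work, we assume exact arithmetic with algebraic operations of bounded degree.

\begin{theorem}
\label{thm:stretch}
The stretch factor of a connected plane straight-line graph with $n$ vertices can be computed in expected time $\Ot(n^{3/2})$.
\end{theorem}

\begin{proof}
Apply \cref{thm:partition} and discard the pairs $(u,u)$. Consider a remaining product $A\times B$ with hub $h$, and let $m=\max(|A|,|B|)$. Some pair in it has $d(u,v)/|uv|$ greater than a given $\lambda>0$ if and only if
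\[
\min_{u\in A}\Bigl(|uv|-\frac{d(u,h)}{\lambda}\Bigr)<\frac{d(h,v)}{\lambda}
\]
for some $v\in B$. We can decide this in time $O(m\log m)$ by constructing the Euclidean additively weighted Voronoi diagram of $A$~\cite{For} and locating the points of $B$ in it. Halving both $A$ and $B$ expresses the largest ratio as the maximum of four subproblems with parameter at most $\lceil m/2\rceil$. Chan~\cite{Chan} proved that a problem with such a decomposition and an $O(m\log m)$ decision algorithm can be solved exactly in expected time $O(m\log m)$. Summing over the products gives the result.
\end{proof}

\begin{theorem}
\label{thm:sums}
In an $n$-vertex weighted directed planar graph, each of the following can be computed deterministically in time $\Ot(n^{3/2})$:
\begin{itemize}
\item the product of the distance matrix with a given vector $z$, and in particular the sum of distances from each vertex, the median vertex, and the Wiener index;
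\item for every vertex $u$, the number of vertices within a given distance $r_u$ from it;
\item the distance of any given rank among all $n^2$ distances.
\end{itemize}
\end{theorem}

\begin{proof}
A product $A\times B$ with hub $h$ contributes
\[
d(u,h)\sum_{v\in B}z_v+\sum_{v\in B}d(h,v)z_v
\]
to the entry of each $u\in A$, and the two sums need be computed only once. For counting, sort each $B$ by distance from $h$ and search it for $r_u-d(u,h)$. After this sorting, the $n^2$ distances form $\Ot(n^{3/2})$ sorted lists, one for each product and each $u\in A$, with constant-time access to their entries. Selection in the union of $m$ sorted lists of length at most $n$ takes time $O(m\log n)$~\cite{FJ}.
\end{proof}

When shortest paths are unique, the \emph{betweenness centrality} of a vertex is the number of shortest paths that have it as an interior vertex.

\begin{corollary}
\label{cor:betweenness}
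In a planar graph with positive lengths and unique shortest paths, all betweenness centralities can be computed in time $\Ot(n^{3/2})$.
\end{corollary}

\begin{proof}
Every distance stored in our partition is obtained by adding up the dart lengths along a shortest walk. Record these additions, together with the additions and integer multiples by which \cref{thm:sums} forms the Wiener index. The result is a linear circuit of size $\Ot(n^{3/2})$ whose inputs are the dart lengths. The coefficient of an original dart in its output is the number of shortest paths that use the dart. One backward pass through the circuit finds all these coefficients~\cite{BS}. The centrality of $v$ is the sum of the coefficients of the darts entering $v$, minus $n-1$.
\end{proof}

\subsection{A reduction from negative triangles}

The \emph{negative triangle problem} asks, for $N\times N$ integer matrices $P$, $Q$ and $R$, whether $P_{ij}+Q_{ic}+R_{jc}<0$ for some $i$, $j$ and $c$. It is equivalent to all-pairs shortest paths under subcubic reductions~\cite{VW}.

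\begin{theorem}
\label{thm:triangle}
Suppose that the Wiener index of undirected planar graphs with polynomially bounded positive integer lengths can be computed in time $O(n^\beta)$, where $\beta\ge1$. Then the negative triangle problem with polynomially bounded entries can be solved in time $O(N^{2\beta})$.
\end{theorem}

\begin{proof}
Let $\eta$ exceed the absolute values of all entries. On one hemisphere draw the graph of \cref{ex:grid} for $P$. On the other draw its mirror image for the zero matrix, with terminals $x'_i$ and $y'_j$. For $1\le c\le N$, add vertices $u_{ic}$ and $v_{jc}$ along the equator. Join $u_{ic}$ to $x_i$ with length $Z+3\eta c+Q_{ic}$ and to $x'_i$ with length $Z$. Join $v_{jc}$ to $y_j$ with length $Z-3\eta c+R_{jc}$ and to $y'_j$ with length $Z$. This graph is planar and has $O(N^2)$ vertices. For a large enough polynomially bounded $Z$, a shortest path from $u_{ic}$ to $v_{jc'}$ uses only two of the new edges, so
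\[
d(u_{ic},v_{jc'})=2Z+\Gamma_{ij}+\min\bigl(0,\;3\eta(c-c')+P_{ij}+Q_{ic}+R_{jc'}\bigr).
\]
The minimum equals its first argument when $c>c'$ and its second when $c<c'$. Its sum over these cases can be found in time $O(N^2)$, as can the sum of the terms $2Z+\Gamma_{ij}$. So the total of the displayed distances determines $\sum_{i,j,c}\min(0,P_{ij}+Q_{ic}+R_{jc})$, which is nonzero exactly when there is a negative triangle.

To obtain this total, form four graphs by duplicating all the vertices $u_{ic}$, all the vertices $v_{jc}$, both, or neither. A duplicate has the same neighbors and edge lengths as its original, and changes no existing distance. In the alternating sum of the four Wiener indices, only the distances between the two kinds of duplicates remain.
\end{proof}

\section{Discussion}

We have determined the worst-case size of hub partitions of planar graphs to within a factor of $\log^4n$, and used them to compute stretch factors and distance sums. We have not shown that the exponent $3/2$ is optimal for either computational problem. \cref{ex:lower} applies only to algorithms that work through hub partitions. \cref{thm:triangle} applies to all algorithms for the Wiener index, but Alman and Vassilevska Williams~\cite{AV} have recently shown that all-pairs shortest paths, and hence negative triangles, can be found in truly subcubic time. It would be interesting to know whether their algebraic methods also give a saving here. A near-linear algorithm for the Wiener index would still require a near-quadratic algorithm for negative triangles. For stretch factors, and for unweighted graphs, we know of no such barrier. Another natural question is whether \cref{thm:partition} extends to graphs of bounded genus, where Voronoi cells remain star-shaped but the sites in \cref{lem:arc} may form several intervals.

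\end{document}
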